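\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ax}{\mathrm{ax}}
\newcommand{\mer}{\mathrm{m}}
\newcommand{\sw}{\mathrm{s}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Generic global Hadamard well-posedness]{Global Hadamard well-posedness for the axisymmetric Navier--Stokes equations with generic force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
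We study the Hadamard well-posedness of weak Leray--Hopf solutions for all time and for large data. Let $u_0$ be any axisymmetric field of finite energy, with arbitrary swirl. We prove that, for a Baire-generic axisymmetric force in $L^1_tL^2_x+L^2_t\dot H^{-1}_x$, there is exactly one weak Leray--Hopf solution. It satisfies the energy equality and depends continuously on the datum and the force in the energy norm on $(0,\infty)$. Neither the competing solutions nor the perturbations need be symmetric. The word generic cannot be removed, since forces producing non-uniqueness are dense. The main step is a global regularity theorem: every smooth, compactly supported axisymmetric datum generates a global smooth solution once we add a suitable torque, arbitrarily small in $L^2_t\dot H^{-1}_x$ and supported in an arbitrarily thin tube around the axis.

\section{Introduction}

Hadamard asks three things of an evolution problem: that it have a solution, that it have only one, and that small changes in the data cause small changes in the solution. We examine these requirements, on the whole time axis and without smallness, for the Navier--Stokes equations
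\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0,\qquad u(\cdot,0)=u_0
\end{equation}
in $\R^3\times(0,\infty)$. Let $J$ be the space of divergence-free fields in $L^2(\R^3)$, and set
\[
\cE:=L^\infty_tL^2_x\cap L^2_t\dot H^1_x,\qquad
\cX:=L^2_t\dot H^{-1}_x,\qquad
\cF:=L^1_tL^2_x+\cX,
\]
with time running over $(0,\infty)$. The space $\cF$ contains both classes of forces customary in Leray's theory. Given $(u_0,f)\in J\times\cF$, we call $u$ a \textit{weak Leray--Hopf solution} if
\begin{itemize}
\item $u\in C_w([0,\infty);J)\cap\cE$,
\item $u$ satisfies \eqref{NS} in the sense of distributions,
\item for every $t\ge0$,
\begin{equation}\label{EI}
\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\,dt'\le\|u_0\|_2^2+2\int_0^t\langle f,u\rangle\,dt'.
\end{equation}
\end{itemize}
Such a solution exists for every pair $(u_0,f)$, see \cite{Le} and \cite[Chapter V]{Sohr}. The next definition expresses Hadamard's other two requirements. It is a global form of Definition 1 in Barker's paper \cite{B19}, in which the force may also vary.

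\begin{definition}\label{defwp}
A pair $(u_0,f)\in J\times\cF$ is \textit{\textbf{globally Hadamard well-posed}} if it has a weak Leray--Hopf solution $u$ with the following property. There is a function $\Psi$, with $\lim_{\delta\downarrow0}\Psi(\delta)=\Psi(0)=0$, such that
\[
\|v-u\|_{\cE}\le\Psi\big(\|v_0-u_0\|_2+\|h-f\|_{\cF}\big)
\]
for every $(v_0,h)\in J\times\cF$ and every weak Leray--Hopf solution $v$ associated with $(v_0,h)$.
\end{definition}

In particular, such a pair has only one weak Leray--Hopf solution.

For $f=0$, Barker \cite{B19} proved an estimate of this kind on a short time interval when $u_0\in J\cap VMO^{-1}\cap\dot B^s_{q,q}$, with $q>3$ and $-1+\frac2q<s<0$. It has since become clear that \eqref{NS} is not well-posed for all data \cite{ABC,HWY}. This leaves the following question.
\begin{itemize}
\item[] \textbf{(Q) Is the failure of global Hadamard well-posedness typical, or is it exceptional?}
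\end{itemize}

We answer \textbf{(Q)} for axisymmetric data with swirl, a class in which global regularity is open. In cylindrical coordinates $(r,\theta,z)$, a field $v=v^re_r+v^\theta e_\theta+v^ze_z$ is \textit{axisymmetric} if its three components do not depend on $\theta$. We write $J_\ax$, $\cX_\ax$ and $\cF_\ax$ for the axisymmetric subspaces. An axisymmetric force parallel to $e_\theta$ is called a \textit{torque}, and $\cT$ is the space of torques in $\cX$. Our main result is the following.

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item[(i)] Let $u_0\in J_\ax$. The forces $f\in\cF_\ax$ for which $(u_0,f)$ is globally Hadamard well-posed form a dense $G_\delta$ subset of $\cF_\ax$.
\item[(ii)] The globally Hadamard well-posed pairs in $J_\ax\times\cX_\ax$ form a dense $G_\delta$ subset of that space. If $u_0\in J_\ax$ is smooth and compactly supported, then {\rm(i)} also holds with $\cF_\ax$ replaced by $\cX_\ax$ or by $\cT$.
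\item[(iii)] For every globally Hadamard well-posed pair in $J_\ax\times\cF_\ax$, the solution is axisymmetric, belongs to $C([0,\infty);J)$, is a limit in $\cE$ of smooth solutions, and satisfies \eqref{EI} with equality for all $t\ge0$.
\end{enumerate}
\end{theorem}

Part (i) assumes nothing about $u_0$ beyond symmetry and finite energy. No symmetry is imposed on $v$, $v_0$ or $h$ in Definition \ref{defwp}, so generically there is no spontaneous breaking of the symmetry either.

Theorem \ref{main} rests on the following regularity result.

\begin{theorem}\label{torque}
Let $a\in C_0^\infty(\R^3)$ be divergence-free and axisymmetric, and let $f\in C_0^\infty(\R^3\times[0,\infty))$ be axisymmetric. There are constants $C$ and $\eta_0>0$, depending on $a$ and $f$, such that the following holds. For every $\eta\in(0,\eta_0]$ there is a smooth torque $g$ with
\begin{equation}\label{gsmall}
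\operatorname{supp}g\subset\{r\le e^{-1/\eta}\},\qquad \|g\|_{\cX}\le C\eta,
\end{equation}
for which \eqref{NS}, with datum $a$ and force $f+g$, has a smooth axisymmetric solution $u\in C([0,\infty);J)\cap\cE$. Moreover,
\begin{equation}\label{H1bound}
\sup_{t\ge0}\|\nabla u(t)\|_2\le Ce^{6/\eta}.
\end{equation}
\end{theorem}

Thus, if an axisymmetric flow with such data can blow up, an arbitrarily small torque prevents this and all later singularities.

\subsection{Comparison with previous literature}

\subsubsection*{Continuous dependence}
The estimates of Leray \cite{Le}, Prodi \cite{Prodi} and Serrin \cite{Serrin} compare a weak solution with a strong one. They were extended to rougher critical data by Chemin \cite{Chemin} and Barker \cite{B18,B19}; see also Lemari\'e-Rieusset \cite{LR}. All of these results need a strong solution for the given data, and they hold only while it exists. Theorem \ref{main} gives no explicit modulus $\Psi$. On the other hand, it is global in time, and the solutions it concerns need not be strong.

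\subsubsection*{Ill-posedness}
Following the programme of Jia and \v Sver\'ak \cite{JS}, Albritton, Bru\'e and Colombo \cite{ABC} found two weak Leray--Hopf solutions with zero datum and the same force in $L^1_tL^2_x$. Hofmanov\'a, Zhu and Zhu \cite{HZZ} showed that forces with this property are dense. Hou, Wang and Yang \cite{HWY} gave a computer-assisted proof of non-uniqueness without force. Both \cite{ABC} and \cite{HWY} are built on axisymmetric profiles, so this symmetry does not protect against non-uniqueness. Blow-up with a smooth force was announced in \cite{OAI}, see also \cite{LeiRen}, and the density of forces causing blow-up is studied in \cite{CCN}. Density does not decide \textbf{(Q)}. In the axisymmetric class, Theorem \ref{main} shows that the ill-posed pairs form a meagre set.

\subsubsection*{Generic solvability}
The closest earlier results are those of Fursikov \cite{Fur} (see also \cite{Temam}) and of Sohr and von Wahl \cite{SvW}. Without any symmetry, they show that forces admitting a strong solution are dense in $L^s_tH^{-1}_x$ for $s<\frac43$, and in $L^s_tL^q_x$ for $\frac2s+\frac3q>4$, respectively. The work $\int\langle f,u\rangle\,dt$ is not controlled by the energy in these topologies. Consequently they give no stability estimate for weak solutions, and generic uniqueness does not follow. In terms of scaling, that requires $s=2$ in the first scale and $\frac2s+\frac3q=\frac72$ in the second.

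Theorem \ref{torque} reaches the exponent $s=2$ for axisymmetric flows. To our knowledge, Theorem \ref{main} is the first generic uniqueness theorem for weak Leray--Hopf solutions in a class of large three-dimensional flows whose regularity is unknown. The passage from a dense set of stable problems to a residual set of well-posed ones is a classical use of Baire's theorem. It goes back to Orlicz \cite{Orlicz}; see \cite{PLL} for transport equations.

\subsubsection*{Axisymmetric flows}
Flows without swirl are globally regular by the work of Ladyzhenskaya \cite{Lady} and of Ukhovskii and Yudovich \cite{UY}. We use their estimate for $\omega^\theta/r$, and the well-known maximum principle for $ru^\theta$ (see \cite{CL}). Chen, Fang and Zhang \cite{CFZ}, Lei and Zhang \cite{LZ} and Wei \cite{Wei} proved that regularity follows if $ru^\theta$ tends to zero at the axis at a suitable rate, even a logarithmic one. Their work shows that the axisymmetric problem is critical, and it suggests that a small intervention could suffice. Globally regular modifications of the axisymmetric system appear in \cite{HLW}. Our proof uses none of these criteria or models.

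\subsection{Novelty of our results}

Many modifications of \eqref{NS} have global smooth solutions. The difficulty is to find one whose error, viewed as a force, tends to zero in $\cF$. For Leray's mollified system the error is $\dv\big((u-\phi_\ell*u)\otimes u\big)$. To make it small in $\cX$ one would want compactness in $L^4_{t,x}$, which the energy does not provide. Cutting off the whole velocity near the axis meets the same obstacle. We make two observations.

The first is that only the swirl has to be removed near the axis, and that the resulting error is no larger than the viscous term. Indeed, $ru^\theta$ is bounded, while $u^r/r$ and $u^\theta/r$ are components of $\nabla u$. The axis has zero capacity, so the classical logarithmic cut-off $\chi$ vanishes near it and satisfies $r|\nabla\chi|\lesssim\eta$. This gains the factor $\eta$ in \eqref{gsmall}.

The second observation tells us how to cut off the swirl without losing the maximum principle. We evolve an \textit{auxiliary} swirl $S$ by the exact linear swirl equation, but the fluid feels only $\chi S$. The field $S$ keeps the maximum principle, and $\chi S$ vanishes near the axis, which gives regularity. The coupled system does not conserve energy. However, its defect is a commutator of size $\eta$ times the dissipation, so the energy estimate closes for data of any size.

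\subsection{Points of independent interest and further remarks}

\subsubsection{The exceptional set}
The residual set in Theorem \ref{main}(i) has empty interior. The following consequence of \cite{ABC} is in the spirit of \cite{HZZ}.

\begin{pro}\label{dense}
For every $u_0\in J_\ax$, the forces for which $(u_0,f)$ has more than one weak Leray--Hopf solution are dense in $\cF_\ax$.
\end{pro}

\subsubsection{Conjectures and remarks}
Our results leave two things open. They concern generic forces, so they decide neither uniqueness nor regularity for a prescribed force such as $f=0$. Also, the proof of Theorem \ref{torque} uses the symmetry in an essential way, and we have not proved the following statement.
\begin{itemize}
\item[] \textbf{(C)} The globally Hadamard well-posed pairs are residual in $J\times\cF$.
\end{itemize}
Without symmetry we can show the following. It reduces \textbf{(C)} to a density statement for the supercritical class $L^4_{t,x}$ of J.-L. Lions \cite{JLL}.

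\begin{pro}\label{lions}
Let $\mathcal C$ be the closure in $J\times\cF$ of the set of pairs having a weak Leray--Hopf solution in $L^4(\R^3\times(0,\infty))$. The globally Hadamard well-posed pairs in $\mathcal C$ form a dense $G_\delta$ subset of $\mathcal C$.
\end{pro}

\section{Preliminaries}

\subsection{General notation}
We write $x=(y,z)$ with $y\in\R^2$ and $r=|y|$. The norm of $L^q(\R^3)$ is $\|\cdot\|_q$, the $L^2$ pairing is $\langle\cdot,\cdot\rangle$, and $\mathbb P$ is the Leray projector. We abbreviate $L^2(0,T;X)$ to $L^2_TX$.

\subsection{Function spaces}
The space $\dot H^1\subset L^6$ has norm $\|\nabla v\|_2$, and $\dot H^{-1}$ is its dual. We put
\[
\|u\|_\cE^2:=\sup_{t\ge0}\|u(t)\|_2^2+\int_0^\infty\|\nabla u\|_2^2\,dt,\qquad
\|f\|_\cF:=\inf_{f=f_1+f_2}\big(\|f_1\|_{L^1_tL^2_x}+\|f_2\|_\cX\big).
\]
Then $\cF$ is a Banach space and
\begin{equation}\label{dual}
\int_0^\infty|\langle f,u\rangle|\,dt\le\|f\|_\cF\|u\|_\cE .
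\end{equation}
By \eqref{EI} and \eqref{dual}, every weak Leray--Hopf solution satisfies $\|u\|_\cE\le C(\|u_0\|_2+\|f\|_\cF)$. We use the standard inequalities $\|v\|_6\le C\|\nabla v\|_2$ and
\[
\|v\|_3\le C\|v\|_2^{\frac12}\|\nabla v\|_2^{\frac12},\qquad
\|v\|_4\le C\|v\|_2^{\frac14}\|\nabla v\|_2^{\frac34},\qquad
\|v\|_\infty\le C\|\nabla v\|_2^{\frac12}\|\Delta v\|_2^{\frac12}.
\]

\subsection{Decompositions of axisymmetric fields}\label{secax}
Let $R_\varphi$ be the rotation by the angle $\varphi$ about the $z$-axis, and let $\sigma(x_1,x_2,x_3)=(x_1,-x_2,x_3)$. Define
\[
Av(x):=\frac1{2\pi}\int_0^{2\pi}R_\varphi^{-1}v(R_\varphi x)\,d\varphi,\qquad \Sigma v(x):=\sigma v(\sigma x).
\]
The operator $A$ projects onto axisymmetric fields. The \textit{meridional} and \textit{swirl} parts of an axisymmetric field are
\[
v^\mer:=\tfrac12(v+\Sigma v)=v^re_r+v^ze_z,\qquad v^\sw:=\tfrac12(v-\Sigma v)=v^\theta e_\theta .
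\]
The swirl part is always divergence-free.

All these operators preserve smoothness, compact support and the divergence-free condition, and they are contractions on $L^2$, $\dot H^{\pm1}$, $\cX$ and $\cF$. Smooth compactly supported fields are dense in $J$, $\cX$ and $\cF$. Hence $J_\ax$, $\cX_\ax$, $\cF_\ax$ and $\cT$ are Banach spaces, and in each of them the smooth compactly supported elements are dense.

\begin{lemma}\label{axlemma}
Let $v$ be axisymmetric.
\begin{enumerate}
\item[(a)] If $v\in\dot H^1$, then $|\nabla v|^2=|\nabla v^\mer|^2+|\nabla v^\sw|^2$, and
\[
\Big|\frac{v^r}{r}\Big|\le|\nabla v^\mer|,\qquad
|\nabla v^\sw|^2=|\partial_rv^\theta|^2+|\partial_zv^\theta|^2+\Big|\frac{v^\theta}{r}\Big|^2 .
\]
\item[(b)] If $v=v^\sw\in L^2$, then $\|v\|_{\dot H^{-1}}\le\|rv\|_2$.
\item[(c)] If $v=v^\sw$ lies in $H^m$ for all $m$, then so does the function $v^\theta/r$, and $\|v^\theta/r\|_{H^m}\le C_m\|v\|_{H^{m+1}}$.
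\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $|\nabla v|^2=|\partial_rv|^2+|\partial_zv|^2+r^{-2}|\partial_\theta v|^2$ and $\partial_\theta v=v^re_\theta-v^\theta e_r$.

For (b), let $\phi$ be a test field. By (a),
\[
|\langle v,\phi\rangle|=|\langle v,A\phi\rangle|\le\|rv\|_2\,\big\|(A\phi)^\theta/r\big\|_2\le\|rv\|_2\|\nabla\phi\|_2 .
\]

For (c), put $k=(\curl v)^z=r^{-1}\partial_r(rv^\theta)$. Integrating from the axis gives
\[
\frac{v^\theta}{r}(y,z)=\int_0^1\tau\,k(\tau y,z)\,d\tau .
\]
For $0<\tau\le1$, the function $k(\tau y,z)$ has $H^m$ norm at most $\tau^{-1}\|k\|_{H^m}$, and the claim follows.
\end{proof}

\section{Properties of strong solutions of the Navier--Stokes equations}

No symmetry is needed in this section. A \textit{strong solution} for $(u_0,f)\in J\times\cF$ is a distributional solution $u\in C([0,\infty);J)\cap\cE$ of \eqref{NS} such that
\[
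N(u):=\int_0^\infty\|\nabla u\|_2^4\,dt<\infty .
\]

\subsection{Stability of strong solutions}
The next lemma is the classical estimate of Prodi and Serrin. We include the proof because we need it for forces in $\cF$.

\begin{lemma}\label{stab}
Let $u$ be a strong solution for $(u_0,f)$. Then $u$ satisfies \eqref{EI} with equality. If $v$ is a weak Leray--Hopf solution for $(v_0,h)$, then
\begin{equation}\label{stabest}
\|v-u\|_\cE\le C_0e^{C_0N(u)}\big(\|v_0-u_0\|_2+\|h-f\|_\cF\big),
\end{equation}
where $C_0$ is universal.
\end{lemma}

\begin{proof}
We have $u\in L^4_tL^6_x$ and $v\cdot\nabla v\in L^{4/3}_tL^{6/5}_x$. Likewise $v\in L^4_tL^3_x$ and $u\cdot\nabla u\in L^{4/3}_tL^{3/2}_x$. We may therefore mollify both equations in space, differentiate the scalar product of the mollified solutions, and pass to the limit. This gives
\begin{multline*}
\langle u(t),v(t)\rangle+2\int_0^t\langle\nabla u,\nabla v\rangle\,dt'\\
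=\langle u_0,v_0\rangle+\int_0^t\big(\langle f,v\rangle+\langle h,u\rangle-\langle u\cdot\nabla u,v\rangle-\langle v\cdot\nabla v,u\rangle\big)\,dt' .
\end{multline*}
This identity does not use the energy inequality for $v$. Taking $v=u$ gives the energy equality for $u$.

For general $v$, put $w=v-u$. For almost every time,
\[
\langle u\cdot\nabla u,v\rangle+\langle v\cdot\nabla v,u\rangle=-\langle w\cdot\nabla u,w\rangle .
\]
Combining the identity with \eqref{EI} for $u$ and $v$, we get
\[
\|w(t)\|_2^2+2\int_0^t\|\nabla w\|_2^2\,dt'\le\|w(0)\|_2^2+2\int_0^t\big(\langle h-f,w\rangle-\langle w\cdot\nabla u,w\rangle\big)\,dt' .
\]
Now $2|\langle w\cdot\nabla u,w\rangle|\le\|\nabla w\|_2^2+C\|\nabla u\|_2^4\|w\|_2^2$. By \eqref{dual} and Gronwall's lemma,
\[
\|w\|_\cE^2\le2e^{CN(u)}\big(\|w(0)\|_2^2+2\|h-f\|_\cF\|w\|_\cE\big).
\]
This implies \eqref{stabest}.
\end{proof}

Give $J\times\cF$ the norm $\|u_0\|_2+\|f\|_\cF$. For $P\in J\times\cF$, let $\mathcal S_\delta(P)$ be the set of all weak Leray--Hopf solutions associated with pairs at distance less than $\delta$ from $P$. Define
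\[
\osc P:=\inf_{\delta>0}\operatorname{diam}_\cE\mathcal S_\delta(P).
\]

\begin{lemma}\label{osclemma}
\leavevmode
\begin{enumerate}
\item[(a)] $P$ is globally Hadamard well-posed if and only if $\osc P=0$.
\item[(b)] For each $n\ge1$, the set $\mathcal O_n:=\{P:\osc P<1/n\}$ is open.
\item[(c)] If $P'$ has a strong solution $u$, then $\osc P\le2C_0e^{C_0N(u)}\|P-P'\|$ for all $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Definition \ref{defwp} clearly implies $\osc P=0$. Conversely, suppose that $\osc P=0$ and take any weak Leray--Hopf solution $u$ for $P$. Let $\Psi(\delta)$ be the supremum of $\|v-u\|_\cE$ over the solutions $v$ associated with pairs at distance at most $\delta$ from $P$. This is finite by the energy bound, and $\lim_{\delta\downarrow0}\Psi(\delta)=\Psi(0)=0$.

(b) If $\|P-P'\|<\delta/2$, then $\mathcal S_{\delta/2}(P')\subset\mathcal S_\delta(P)$.

(c) By Lemma \ref{stab}, $\mathcal S_\delta(P)$ lies in the ball with centre $u$ and radius $C_0e^{C_0N(u)}(\|P-P'\|+\delta)$.
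\end{proof}

\subsection{Changing the initial data}
The stability constant of a strong solution may be very large, so approximating a rough datum once will not suffice. The following lemma lets us change the datum afterwards while keeping this constant essentially fixed.

\begin{lemma}\label{change}
Let $u\in L^\infty_tH^1_x$ be a strong solution for $(a,f)$, with $a\in J\cap H^1$, and let $a'\in J\cap H^1$. For $\tau>0$, the field
\[
u_\tau:=u+(1-t/\tau)_+(a'-a)
\]
is a strong solution for a pair $(a',f_\tau)$, where $f_\tau=f$ for $t>\tau$. Moreover,
\[
\limsup_{\tau\downarrow0}\|f_\tau-f\|_\cF\le\|a'-a\|_2,\qquad\lim_{\tau\downarrow0}N(u_\tau)=N(u).
\]
If $u$, $f$ and $a'$ are axisymmetric, so is $f_\tau$.
\end{lemma}

\begin{proof}
With $d=u_\tau-u$, we may take
\[
f_\tau-f=-\tau^{-1}\mathbf 1_{\{t<\tau\}}(a'-a)+\dv\big(u\otimes d+d\otimes u+d\otimes d-\nabla d\big).
\]
The first term has norm $\|a'-a\|_2$ in $L^1_tL^2_x$. Since $H^1\subset L^4$, the tensor in the second term is bounded in $L^2(\R^3)$, uniformly in $t$ and $\tau$. It vanishes for $t>\tau$, so the second term is $O(\tau^{1/2})$ in $\cX$. Similarly, $N(u_\tau)-N(u)=O(\tau)$.
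\end{proof}

\section{The torque}

In this section we prove Theorem \ref{torque}. The constants $C$ depend on $a$ and $f$, but not on $\eta$ or on time. The letter $c$ denotes universal constants.

\subsection{Expression for the torque}
Fix a smooth function $H:\R\to[0,1]$ with $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$. For $0<\eta\le1$, put
\[
\rho:=e^{-2/\eta},\qquad R:=e^{-1/\eta},\qquad\chi(r):=H\big(\eta\log(r/\rho)\big).
\]
Then $\chi=0$ for $r\le\rho$ and $\chi=1$ for $r\ge R$. Also $R\le\eta$ and
\begin{equation}\label{chi}
r|\chi'|+r^2|\chi''|\le c\eta .
\end{equation}

To keep the initial datum unchanged, we use the fixed field
\[
Z(x,t):=(1-H(t))(1-\chi(r))\,a^\sw(x),\qquad t\ge0 .
\]
The field $a^\sw$ is smooth and vanishes on the axis. Hence
\begin{equation}\label{Z}
|Z|+|\partial_tZ|\le Cr,\qquad|\nabla Z|\le C,\qquad\operatorname{supp}Z\subset\{r\le R,\ |z|\le C,\ t\le1\}.
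\end{equation}

For vector fields $b$ and $V$, write
\[
\cL_bV:=\partial_tV-\Delta V+b\cdot\nabla V+V\cdot\nabla b .
\]
We consider the following system for the unknowns $b$ and $S$:
\begin{align}
&\partial_tb-\Delta b+\mathbb P\big(b\cdot\nabla b+W\cdot\nabla W\big)=\mathbb Pf^\mer,&&b(\cdot,0)=a^\mer,\label{beq}\\
&\cL_bS=f^\sw,&&S(\cdot,0)=a^\sw,\label{Seq}\\
&W:=\chi S+Z .\label{Wdef}
\end{align}

Multiplication by $\chi$ is bounded on every $H^m$. So this is a semilinear parabolic system whose quadratic terms obey the same Sobolev estimates as those of \eqref{NS}. The usual contraction argument in $C([0,T];H^1)\cap L^2_TH^2$ gives a unique solution on a maximal interval $[0,T^*)$, with $\dv b=0$. It belongs to $C^\infty([0,T^*);H^m)$ for all $m$, and
\begin{equation}\label{crit}
T^*<\infty\quad\Longrightarrow\quad\lim_{t\uparrow T^*}\big(\|b(t)\|_{H^1}+\|S(t)\|_{H^1}\big)=\infty .
\end{equation}

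The system and its data are invariant under rotations about the axis and under $(b,S)\mapsto(\Sigma b,-\Sigma S)$. By uniqueness, $b$ and $S$ are axisymmetric and have the form
\[
b=b^re_r+b^ze_z,\qquad S=se_\theta,\qquad W=we_\theta .
\]
For such fields, $W\cdot\nabla W=-r^{-1}w^2e_r$ and
\begin{equation}\label{Lscalar}
\cL_b(se_\theta)=\Big(\partial_ts+b\cdot\nabla s+\frac{b^r}{r}s-\Delta s+\frac{s}{r^2}\Big)e_\theta .
\end{equation}

Now define
\begin{equation}\label{udef}
u:=b+W,\qquad g:=\cL_bW-f^\sw .
\end{equation}
Then $u$ is divergence-free and $u(\cdot,0)=a$. Adding $\cL_bW$ to both sides of \eqref{beq} shows that $u$ solves \eqref{NS} with force $f+g$.

By \eqref{Seq} and \eqref{Lscalar}, $g=g_1+g_2$, where
\begin{align}
g_1&=\Big(\chi'b^rs-2\chi'\partial_rs-\big(\chi''+\frac{\chi'}{r}\big)s\Big)e_\theta,\label{g1}\\
g_2&=\cL_bZ-(1-\chi)f^\sw .\label{g2}
\end{align}
Thus $g$ is a smooth torque supported in $\{r\le R\}$.

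\subsection{Estimate of the torque}
We begin with two bounds for the auxiliary swirl. Let
\[
G:=\|ra^\sw\|_\infty+\int_0^\infty\|rf^\sw(t)\|_\infty\,dt .
\]

\begin{lemma}\label{Slemma}
For every $T<T^*$ we have $|rs|\le G$ on $\R^3\times[0,T]$, and
\begin{equation}\label{Senergy}
\|S(T)\|_2^2+\|\nabla S\|_{L^2_TL^2}^2\le\|a\|_2^2+2G^2\|\nabla b\|_{L^2_TL^2}^2+2\|f\|_\cX^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Lscalar}, away from the axis the function $\Gamma:=rs$ satisfies
\[
\mathcal D\Gamma=rf^\theta,\qquad\text{where }\ \mathcal D:=\partial_t+b\cdot\nabla-\Delta+\frac2r\partial_r .
\]
On $[0,T]$ the fields $b$ and $S$ are bounded. Hence $\Gamma$ vanishes on the axis and grows at most linearly in $x$. If $K>2+\sup|b|$, then
\[
\mathcal D\big(e^{Kt}(1+|x|^2)\big)=e^{Kt}\big(K(1+|x|^2)+2b\cdot x-2\big)>0 .
\]
For $\varepsilon>0$ consider
\[
\Theta:=\pm\Gamma-\|ra^\sw\|_\infty-\int_0^t\|rf^\sw\|_\infty\,dt'-\varepsilon e^{Kt}(1+|x|^2).
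\]
This function is negative at $t=0$, on the axis and for large $|x|$. Off the axis it satisfies $\mathcal D\Theta<0$. At a first zero of $\Theta$ we would have $\mathcal D\Theta\ge0$, so $\Theta$ stays negative. Letting $\varepsilon\downarrow0$ gives $|\Gamma|\le G$.

Next we test \eqref{Seq} with $S$. Writing $r^{-1}b^rs^2=\Gamma\,(b^r/r)(s/r)$ and using Lemma \ref{axlemma}(a), we get
\[
\frac12\frac{d}{dt}\|S\|_2^2+\|\nabla S\|_2^2=-\int\frac{b^r}{r}s^2\,dx+\langle f,S\rangle
\le\big(G\|\nabla b\|_2+\|f\|_{\dot H^{-1}}\big)\|\nabla S\|_2 .
\]
Young's inequality now gives \eqref{Senergy}.
\end{proof}

The next proposition is the key estimate.

\begin{pro}\label{keyest}
There is $\eta_0>0$ such that, for all $\eta\le\eta_0$ and $T<T^*$,
\begin{gather}
\|g\|_{L^2_T\dot H^{-1}}\le C\eta,\label{gest}\\
\|u(T)\|_2+\|S(T)\|_2+\|\nabla u\|_{L^2_TL^2}+\|\nabla S\|_{L^2_TL^2}\le C .\label{energy}
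\end{gather}
\end{pro}

\begin{proof}
By \eqref{chi}, \eqref{g1} and the bound $|rs|\le G$,
\[
|rg_1|\le c\eta\Big(G\Big|\frac{b^r}{r}\Big|+|\partial_rs|+\Big|\frac sr\Big|\Big).
\]
Parts (a) and (b) of Lemma \ref{axlemma} therefore give
\begin{equation}\label{g1est}
\|g_1\|_{\dot H^{-1}}\le c\eta\big(G\|\nabla b\|_2+\|\nabla S\|_2\big).
\end{equation}

Since $b$ and $Z$ are divergence-free, $b\cdot\nabla Z+Z\cdot\nabla b=\dv(b\otimes Z+Z\otimes b)$. By \eqref{g2} and Lemma \ref{axlemma}(b),
\[
\|g_2\|_{\dot H^{-1}}\le\|r\partial_tZ\|_2+\|\nabla Z\|_2+2\|Z\|_3\|b\|_6+\|r(1-\chi)f^\sw\|_2 .
\]
Using \eqref{Z} and the compact support of $f$, we obtain
\begin{equation}\label{g2est}
\|g_2\|_{L^2_T\dot H^{-1}}\le CR\big(1+\|\nabla b\|_{L^2_TL^2}\big).
\end{equation}

Recall that $R\le\eta$, and that $\|\nabla b\|_2\le\|\nabla u\|_2$ by Lemma \ref{axlemma}(a). Then \eqref{Senergy}, \eqref{g1est} and \eqref{g2est} yield
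\begin{equation}\label{loop1}
\|g\|_{L^2_T\dot H^{-1}}\le C\eta\big(1+\|\nabla u\|_{L^2_TL^2}\big).
\end{equation}
On the other hand, $u$ is a smooth solution of \eqref{NS} with force $f+g$. Hence
\begin{equation}\label{loop2}
\|u(T)\|_2^2+\|\nabla u\|_{L^2_TL^2}^2\le\|a\|_2^2+\|f+g\|_{L^2_T\dot H^{-1}}^2 .
\end{equation}

Together, \eqref{loop1} and \eqref{loop2} give
\[
\|g\|_{L^2_T\dot H^{-1}}\le C_1\eta\big(1+\|g\|_{L^2_T\dot H^{-1}}\big),
\]
where $C_1\ge1$ depends only on $a$ and $f$. The norm on the right is finite because $T<T^*$. Taking $\eta_0=1/(2C_1)$ proves \eqref{gest}. Then \eqref{loop2} and \eqref{Senergy} give \eqref{energy}.
\end{proof}

\subsection{Global regularity}

\begin{proof}[Proof of Theorem \ref{torque}]
Let $\eta\le\eta_0$ and $T<T^*$. Since $\chi=0$ for $r\le\rho$ and $|rs|\le G$, we have for $k=1,2$
\[
\frac{w^2}{r^k}\le2G\rho^{-k}\Big|\frac sr\Big|+\frac{2|Z|^2}{r^k}.
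\]
Therefore \eqref{Z}, \eqref{energy} and Lemma \ref{axlemma}(a) imply
\begin{equation}\label{source}
\big\|w^2/r^k\big\|_{L^2_TL^2}\le C\rho^{-k},\qquad k=1,2 .
\end{equation}

Write $\omega=\curl b=r\Omega e_\theta$ and $\curl f^\mer=r\Phi e_\theta$. By Lemma \ref{axlemma}(c), the functions $\Omega$, $\Phi$ and $w/r$ are smooth in time with values in every $H^m$. Moreover, $\Phi$ has compact support. Taking the curl of \eqref{beq} gives
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega+b\cdot\nabla\omega=b^r\Omega e_\theta+\curl\Big(\frac{w^2}{r}e_r+f^\mer\Big).
\end{equation}
In terms of $\Omega$, this reads
\[
\partial_t\Omega+b\cdot\nabla\Omega-\Delta\Omega-\frac2r\partial_r\Omega=\partial_z\Big(\frac{w^2}{r^2}\Big)+\Phi .
\]

We test the last equation with $\Omega$. The singular term has a good sign, because
\[
-\int_{\R^3}\frac2r\,\Omega\,\partial_r\Omega\,dx=2\pi\int_\R\Omega^2\big|_{r=0}\,dz\ge0 .
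\]
Hence
\[
\frac{d}{dt}\|\Omega\|_2^2+\|\nabla\Omega\|_2^2\le2\big\|w^2/r^2\big\|_2^2+2\|\Phi\|_{\dot H^{-1}}^2 ,
\]
and \eqref{source} gives
\begin{equation}\label{Omega}
\sup_{t\le T}\|\Omega(t)\|_2\le C\rho^{-2}.
\end{equation}

Next we test \eqref{vort} with $\omega$. Since $\|\nabla b\|_2=\|\omega\|_2$, the stretching term is bounded by
\[
\|b\|_6\|\Omega\|_2\|\omega\|_3\le c\|\Omega\|_2\|\omega\|_2^{\frac32}\|\nabla\omega\|_2^{\frac12}.
\]
By Young's inequality,
\[
\frac{d}{dt}\|\omega\|_2^2\le c\|\Omega\|_2^{\frac43}\|\omega\|_2^2+c\big\|w^2/r\big\|_2^2+c\|f\|_2^2 .
\]
We integrate in time. By \eqref{energy}, $\int_0^T\|\omega\|_2^2\,dt\le C$, so \eqref{source} and \eqref{Omega} give
\begin{equation}\label{bH1}
\sup_{t\le T}\|\nabla b(t)\|_2^2\le C\rho^{-\frac83}.
\end{equation}

Finally we test \eqref{Seq} with $-\Delta S$. We have
\[
\|b\cdot\nabla S\|_2+\|S\cdot\nabla b\|_2\le\|b\|_6\|\nabla S\|_3+\|S\|_\infty\|\nabla b\|_2
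\le c\|\nabla b\|_2\|\nabla S\|_2^{\frac12}\|\Delta S\|_2^{\frac12}.
\]
It follows that
\[
\frac{d}{dt}\|\nabla S\|_2^2\le c\|\nabla b\|_2^4\|\nabla S\|_2^2+c\|f\|_2^2 .
\]
Integrating and using \eqref{energy} and \eqref{bH1}, we get
\begin{equation}\label{SH1}
\sup_{t\le T}\|\nabla S(t)\|_2^2\le C\rho^{-\frac{16}3}.
\end{equation}

The bounds \eqref{energy}, \eqref{bH1} and \eqref{SH1} do not depend on $T$, so $T^*=\infty$ by \eqref{crit}. Proposition \ref{keyest} now gives $u\in\cE$ and \eqref{gsmall}. By \eqref{chi}, \eqref{Z} and Lemma \ref{axlemma}(a), $\|\nabla W\|_2\le c\|\nabla S\|_2+C$. Consequently
\[
\sup_{t\ge0}\|\nabla u(t)\|_2\le C\rho^{-\frac83}\le Ce^{6/\eta},
\]
which is \eqref{H1bound}.
\end{proof}

The solution just constructed lies in $L^\infty_tH^1_x$. It is a strong solution, because $N(u)\le\|u\|_\cE^2\sup_t\|\nabla u(t)\|_2^2$.

\section{Proof of Theorem \ref{main}}

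\noindent\textbf{Step 1: reduction to a density statement}\\
By Lemma \ref{osclemma}, the set of globally Hadamard well-posed pairs is $\bigcap_n\mathcal O_n$, and each $\mathcal O_n$ is open in $J\times\cF$. Each of the spaces
\[
\{u_0\}\times\cF_\ax,\qquad J_\ax\times\cX_\ax,\qquad\{u_0\}\times\cX_\ax,\qquad\{u_0\}\times\cT
\]
is complete and is continuously embedded in $J\times\cF$. By Baire's theorem, it suffices to show that every $\mathcal O_n$ meets the space in question in a dense set.

\medskip
\noindent\textbf{Step 2: smooth data, and the proof of (ii)}\\
Let $(a,f)$ be a smooth, compactly supported, axisymmetric pair. Theorem \ref{torque} provides torques $g$, arbitrarily small in $\cX$, such that $(a,f+g)$ has a strong solution. By Lemma \ref{osclemma}(c), $\osc(a,f+g)=0$.

By Section \ref{secax}, such pairs $(a,f)$ are dense in $J_\ax\times\cX_\ax$. For fixed $a$, such forces $f$ are dense in $\cX_\ax$. Those that are torques are dense in $\cT$, and for them $f+g\in\cT$. This proves (ii).

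\medskip
\noindent\textbf{Step 3: arbitrary data, and the proof of (i)}\\
Fix $u_0\in J_\ax$, $f\in\cF_\ax$, $n\ge1$ and $\varepsilon>0$. By Section \ref{secax} and Theorem \ref{torque}, there is an axisymmetric strong solution $u\in L^\infty_tH^1_x$ for a pair $(a,f')\in J_\ax\times\cF_\ax$, with $a\in C_0^\infty$ and
\[
\|a-u_0\|_2<\varepsilon,\qquad\|f'-f\|_\cF<\varepsilon .
\]
Put $K:=2C_0e^{C_0(N(u)+1)}$. Having fixed $K$, choose a second approximation $a'\in J_\ax\cap C_0^\infty$ with
\[
\|a'-u_0\|_2<\min\Big(\varepsilon,\frac1{nK}\Big).
\]
Then $\|a'-a\|_2<2\varepsilon$. For small $\tau$, Lemma \ref{change} gives a strong solution $u_\tau$ for a pair $(a',f_\tau)$, with
\[
f_\tau\in\cF_\ax,\qquad\|f_\tau-f'\|_\cF<2\varepsilon,\qquad N(u_\tau)\le N(u)+1 .
\]
By Lemma \ref{osclemma}(c),
\[
\osc(u_0,f_\tau)\le K\|u_0-a'\|_2<\frac1n .
\]
Thus $(u_0,f_\tau)\in\mathcal O_n$ and $\|f_\tau-f\|_\cF<3\varepsilon$. This proves (i).

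\medskip
\noindent\textbf{Step 4: conclusion}\\
Let $(u_0,f)\in J_\ax\times\cF_\ax$ be globally Hadamard well-posed, with solution $u$. By Section \ref{secax} and Theorem \ref{torque}, there are smooth axisymmetric strong solutions $u_k$ for pairs $(a_k,f_k)$ converging to $(u_0,f)$ in $J\times\cF$. Definition \ref{defwp} gives $u_k\to u$ in $\cE$. Hence $u$ is axisymmetric and belongs to $C([0,\infty);J)$.

Each $u_k$ satisfies the energy equality. By \eqref{dual}, for every $t$,
\[
\Big|\int_0^t\big(\langle f_k,u_k\rangle-\langle f,u\rangle\big)\,dt'\Big|
\le\|f_k-f\|_\cF\|u_k\|_\cE+\|f\|_\cF\|u_k-u\|_\cE\longrightarrow0 .
\]
So the energy equality passes to the limit. This proves (iii) and completes the proof of Theorem \ref{main}.\qed

\section{Proofs of Propositions \ref{dense} and \ref{lions}}

\begin{proof}[Proof of Proposition \ref{dense}]
We use the main theorem of \cite{ABC}: there are $T_0>0$, a force $F\in L^1(0,T_0;L^2)$ and two distinct weak Leray--Hopf solutions on $\R^3\times(0,T_0)$ with force $F$ and zero datum. The force is generated by a self-similar axisymmetric vortex ring, and is therefore axisymmetric.

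We switch the force off at a time when the two solutions differ, and continue both by Leray's theorem. This gives two distinct global solutions. The scaling $F\mapsto\lambda^3F(\lambda x,\lambda^2t)$ multiplies the $L^1_tL^2_x$ norm by $\lambda^{-1/2}$. So, given $\varepsilon>0$, we may assume that $\|F\|_\cF<\varepsilon$.

By Theorem \ref{main}(i), it is enough to approximate a force $f\in\cF_\ax$ for which $(u_0,f)$ is globally Hadamard well-posed. Let $u$ be its solution, and let $Q$ be the projection onto frequencies $|\xi|\le1$. Since $u\otimes u\in L^2_tL^{3/2}_x$, the field $Qu$ solves the heat equation with datum in $L^2$ and source in $\cF$. Such solutions tend to zero in $L^2$ as $t\to\infty$. This is clear for sources with compact support in time, and it follows in general from the energy estimate.

Also, $\|(1-Q)u\|_2\le\|\nabla u\|_2$, which is square integrable in time. Hence there is a time $T$ such that
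\[
u(T)\in H^1,\qquad\|u(T)\|_2<\varepsilon,\qquad\|f\mathbf 1_{\{t>T\}}\|_\cF<\varepsilon .
\]

Apply Lemma \ref{change} to the zero solution, with $a'=u(T)$. It gives an axisymmetric force of norm less than $\varepsilon$, acting on an interval $[T,T+\tau]$, that brings $u(T)$ to rest along a strong solution. After time $T+\tau$ we apply the translate of $F$, and we follow either of its two solutions.

The energy equality holds on $[0,T+\tau]$, so both concatenations are weak Leray--Hopf solutions with datum $u_0$. Their common force is within $3\varepsilon$ of $f$ in $\cF_\ax$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lions}]
Let $u\in L^4_{t,x}$ be a weak Leray--Hopf solution for $(u_0,f)$, and let the subscript $\ell$ denote mollification in space at scale $\ell$. Since $\|\nabla u_\ell\|_2\le\min(\|\nabla u\|_2,C\ell^{-1}\|u\|_2)$, the field $u_\ell$ is a strong solution, and it lies in $L^4_{t,x}$. Its datum is $(u_0)_\ell$ and its force is
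\[
f_\ell+\dv\big(u_\ell\otimes u_\ell-(u\otimes u)_\ell\big).
\]
Both tensors converge to $u\otimes u$ in $L^2_{t,x}$. Hence these pairs belong to $\mathcal C$ and converge to $(u_0,f)$ in $J\times\cF$.

Thus the pairs with a strong solution are dense in the complete metric space $\mathcal C$. The conclusion follows from Lemma \ref{osclemma}.
\end{proof}

\end{document}
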